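# Langlands duality for skein modules of circle bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Langlands duality conjecture for skein modules of Ben-Zvi, Gunningham, Jordan and Safronov for every oriented circle bundle over a closed oriented surface and every connected reductive group. This includes $T^3$ and $\Sigma_g\times S^1$. The proof expresses the skein module as a sum over the fixed loci of the Weyl group on an abelian variety that is the same for a group and its dual.

## 1. Introduction

Let $G$ be a connected complex reductive group. Let $\mathrm{Sk}_G(M)$ be the skein module of $\mathrm{Rep}_qG$, with its standard ribbon structure and $q$ transcendental. Ben-Zvi, Gunningham, Jordan and Safronov conjectured that $\mathrm{Sk}_G(M)\cong \mathrm{Sk}_{G^\vee}(M)$ for semisimple $G$ and closed oriented $M$ [Jor, Conjecture 1.1].

**Previous results.** The verifications reported in [Jor] are in type A. For circle bundles over surfaces of positive genus, the nonabelian dimensions known to us are:

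- $SL_2$ on $\Sigma_g\times S^1$, where the dimension is $2^{2g+1}+2g-1$ (Carrega and Gilmer for $g=1$, and [GM, DW] in general);
- $SL_2$ on torus bundles [Kin];
- $GL_N$ and $SL_N$ on $T^3$ [GJV];
- $GL_N$ on torus bundles [BJVV].

Outside type A the conjecture was open even for $T^3$. On physical grounds, Pei [Pei] predicted that it fails there; see also [Bai, §6.3].

Let $M_{g,n}$ be the oriented circle bundle of Euler number $n$ over the closed oriented surface $\Sigma$ of genus $g$.

**Theorem A.** *For all $G$, $g\ge0$ and $n\in\mathbb Z$, we have $\dim \mathrm{Sk}_G(M_{g,n})=\dim \mathrm{Sk}_{G^\vee}(M_{g,n})$.*

In particular, the predicted failure does not occur. We make no claim about other 3-manifolds.

### The formula

Let $X$ be the character lattice, $Q$ the root lattice and $W$ the Weyl group. Fix a $W$-invariant positive definite rational form on $X$. Put $d_\alpha=(\alpha,\alpha)/2$ and $\alpha^\vee=\alpha/d_\alpha$, and let $X^\vee\subset\mathfrak t=X\otimes\mathbb C$ be the dual lattice. Write $q^r=e^{\pi i\tau r}$ with $\operatorname{Im}\tau>0$. Set
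$$A=\mathfrak t/(X^\vee+\tau X),\qquad u(x)=e^{\pi i(x,x)/\tau}.$$
Let $\Theta^m$ be the $W$-equivariant line bundle on $A$ whose local sections are the $X^\vee$-periodic functions $f$ such that $fu^m$ is $\tau X$-periodic.

A *stratum* is a connected component $Y\subset A$ of the fixed locus of a subgroup of $W$. Let $N_Y$ be its stabiliser, $\Gamma_Y$ its pointwise stabiliser, and $\mathfrak n\subset \mathfrak t$ its normal space. Let $W_Y\subset\Gamma_Y$ be generated by the reflections in the roots $\alpha$ satisfying
$$(\alpha,x)\in\mathbb Z+\tau d_\alpha\mathbb Z\quad\text{for all $x$ over $Y$.}\tag{1}$$
A choice of chamber for $W_Y$ gives $N_Y=W_Y\rtimes N_Y^+$.

Let $\mathcal S_Y$ be the category of $\mathbb C[\mathfrak n]$-bimodules generated by the Soergel bimodules $B_r$ of the simple reflections of $W_Y$ and the graph bimodules of $\Gamma_Y\cap N_Y^+$. It is pivotal (§3). Define $\mathrm{Cusp}_g(Y)$ to be the space of $\mathcal S_Y$-diagrams on the once-punctured surface (§2), modulo:

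- sliding $B_r$-strands across the puncture;
- *degenerate* diagrams, meaning those whose strands are generators fixing a common nonzero vector of the closed chamber.

The group $N_Y^+$ acts on it by transport of structure.

**Theorem B.** *The spaces $\mathrm{Cusp}_g(Y)$ are finite-dimensional, and*
$$\mathrm{Sk}_G(M_{g,n})\cong\bigoplus_{Y\bmod W}\Big(\mathrm{Cusp}_g(Y)\otimes H^0(Y,\Theta^{|n|})^*\Big)^{N_Y^+}.$$

Section 7 deduces new dimension formulas from this.

### Method and credit

The key idea comes from [BJVV], which builds on [GJV, Kin]. At generic $q$, the coinvariants of a quantum torus collapse onto the components of fixed loci, leaving a finite group action. We apply this collapse stratum by stratum, with coefficients (§6).

To reach that setting for general $G$, we describe the skein category of the annulus by Soergel bimodules (§4). Such a description is expected from a conjecture of Cautis and Kamnitzer, which they proved for $SL_N$ [CK]; see also [Eb]. Our argument adapts Kostant–Whittaker reduction [BF], Sevostyanov's twist [Sev], the Etingof–Varchenko dynamical Weyl group, and the category $\mathcal O$ methods of Bernstein–Gelfand, Jantzen and Soergel. Minimal elements are used as in [LY]. Integral Weyl groups are also matched across Langlands duality in [CDR].

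## 2. String nets

Let $\mathcal C$ be a linear pivotal 2-category. Its objects are called *colours*, so a monoidal category has one colour. Put $\Sigma^\circ=\Sigma\setminus\{p\}$. Let $S(\Sigma^\circ;\mathcal C)$ be the span of $\mathcal C$-labelled graphs, modulo isotopy and the relations that hold in discs.

The surface $\Sigma^\circ$ is a disc with $2g$ bands. For a fixed colour $c$ at $p$, the gluing formula [Wal] gives
$$S(\Sigma^\circ;\mathcal C)=\int^{B_1,\dots,B_{2g}\in \mathrm{End}(c)}\mathrm{Hom}\Big(1,\prod_i B_{2i-1}B_{2i}B_{2i-1}^\vee B_{2i}^\vee\Big).\tag{2}$$
Adding direct sums and summands to $\mathcal C$ does not change this space.

Let $\theta$ be a monoidal automorphism of the identity functor. Define $S(\Sigma;\mathcal C,\theta)$ by imposing *slides*: a strand $B$ on one side of $p$ equals the strand on the other side with $\theta_B$ inserted. It suffices to slide generators.

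**Lemma 1.**

(a) *Suppose that the empty disc of every colour is a linear combination of disc diagrams containing a region of colour $c$. Then $S(\Sigma;\mathrm{End}(c),\theta)=S(\Sigma;\mathcal C,\theta)$.*

(b) *Changing the pivotal structure by an automorphism $\epsilon$ has the same effect as replacing $\theta$ by $\theta\epsilon^{\pm(2-2g)}$. Multiplying $\theta$ by conjugation with a unit of $\mathrm{End}(1)$ gives an isomorphic space.*

(c) *Let $\mathcal C$ be $X/Q$-graded. Let $\mathcal C^X$ be the $X$-graded category of pairs $(B,\beta)$, where $\beta\in X$ lifts the degree of $B$. The part of $S(\Sigma;\mathcal C^X,\theta)$ of class $h\in H_1(\Sigma;X)$ equals the part of $S(\Sigma;\mathcal C,\theta)$ of class $h\bmod Q$.*

*Proof.* (a) For a nonempty finite set $P\subset\Sigma^\circ$, consider diagrams that avoid $P$ and have colour $c$ near $P$, modulo slides at $p$. Inserting $\theta$ along an arc from $p$ to $P$ removes the twist. Since $\Sigma\setminus P$ retracts to a graph, the gluing formula shows that this space is the same for $\mathcal C$ and $\mathrm{End}(c)$. So it maps to $S(\Sigma;\mathrm{End}(c),\theta)$, compatibly with enlarging $P$.

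Given any diagram, insert the assumed combination in a small empty disc, puncture the regions of colour $c$ that it provides, and apply this map. Two choices of disc give the same result, because both agree with inserting in both. The disc can be chosen away from any given relation. This defines the inverse map.

(b) Choose a nonvanishing vector field on $\Sigma^\circ$. On each edge insert $\epsilon$ raised to the rotation number of the edge. A slide changes that number by the index $2-2g$. For the second claim, multiply by the unit at $p$.

(c) The class $h$ fixes the degrees of the $B_i$ in (2). The generators, relations and slides then coincide. ∎

Every class in $H_1(\Sigma;X/Q)$ lifts to $H_1(\Sigma;X)$. Hence a graded isomorphism between the spaces of two covers $\mathcal C^X$ gives an isomorphism for the original categories.

## 3. Soergel bimodules on the torus

Let $T=\mathfrak t/X^\vee$, let $R=\mathbb C[X]$ with $e^\mu(x)=e^{2\pi i(\mu,x)}$, and let $\mathbb K=\operatorname{Frac}R$. The group $\Gamma=X\rtimes W$ acts on $X_{\mathbb R}$ by affine maps. It acts on $T$ by $t_\lambda x=xq^{2\lambda}$, which is translation by $\tau\lambda$, so $A=T/X$. The formula $|e^\mu(x)|=|q|^{2(\mu,\bar x)}$ defines an equivariant map $T\to X_{\mathbb R}$, $x\mapsto\bar x$.

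An affine root is a function $a=(\alpha^\vee,\cdot)+k$ with $k\in\mathbb Z$. It has a reflection $s_a\in\Gamma$, and we put $\xi_a=q^{2kd_\alpha}e^\alpha$. The fundamental alcove defines positive and simple affine roots. Let $\Omega$ be its stabiliser. For a simple reflection $s=s_a$, put
$$B_s=\{f+f's:\ f,f'\in R,\ f\equiv f'\bmod (1-\xi_a)\}\subset\mathbb K\rtimes\Gamma .$$
Let $\mathcal S$ be the category of $R$-bimodules generated by the $B_s$ and the $R\omega$, $\omega\in\Omega$, under tensor products, sums and summands.

Its objects are lattices in $\Gamma$-graded $\mathbb K$-spaces. Give these spaces the pivotal structure in which $\mathbb K\gamma$ has dimension $\operatorname{sgn}\gamma$, the determinant of the linear part. The left and right dual lattices of $B_s$ are then both $(1-\xi_a)^{-1}B_s$. So $\mathcal S$ is pivotal. The same convention applies to $\mathcal S_Y$.

The cocycle $\theta_\gamma=\gamma(u)/u$ takes values in $R^\times$, and $\theta_{s_a}=\xi_a^k$. Multiplication by $\theta_\gamma$ on $\mathbb K\gamma$ therefore defines a monoidal automorphism $\theta$ of the identity of $\mathcal S$.

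For $x\in T$, let $O_x$ be the completed local ring. The affine roots with $\xi_a(x)=1$ all vanish at $\bar x$. They form a finite root system $\Phi_x$, with Weyl group $W_x$ and a positive chamber. Call $\gamma$ *$x$-minimal* if it preserves the positivity of $\Phi_x^+$. Each coset $\gamma W_x$ contains exactly one such element. In particular, the stabiliser of $x$ splits as $\Gamma_x=W_x\rtimes\Omega_x$.

Let $\mathcal S_x$ be generated by the ordinary Soergel bimodules of $W_x$ over $O_x$ and the graphs of $\Omega_x$. Conjugation by an $x$-minimal $\gamma$ carries $\mathcal S_x$ to $\mathcal S_{\gamma x}$. Adding the graphs of these $\gamma$ gives a 2-category $\mathcal S^{\rm loc}$ with colours $x\in T$. By Soergel's classification of indecomposables [Soe], its 1-morphisms are determined up to isomorphism by their generic multiplicities.

For $v$ in the closed alcove, let $\mathcal S_v\subset\mathcal S$ be generated by the generators whose group elements fix $v$. Define $\mathcal S_{x,v}\subset\mathcal S_x$ similarly, for $v$ in the closed chamber.

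**Lemma 2.** *The completions of objects of $\mathcal S$ are sums of 1-morphisms of $\mathcal S^{\rm loc}$, and every such 1-morphism occurs as a summand. Likewise, the completions of $\mathcal S_v$ at $(x,x)$ generate $\mathcal S_{x,v}$. A bimodule that is finitely generated on the left, with all completions of this form, lies in $\mathcal S$.*

*Proof.* Let $a$ be simple and $s=s_a$. If $a\notin\Phi_x$, then $O_x\otimes B_s=O_x\oplus O_xs$ and $s$ is $x$-minimal. If $a\in\Phi_x$, then $a$ is simple in $\Phi_x$ and $O_x\otimes B_s$ is the usual Soergel bimodule. This gives the first assertion.

A reduced expression of an $x$-minimal element has only steps of the first kind, so its graph occurs. Now let $a$ be simple in $\Phi_x$ but not a simple affine root. Choose a simple affine root $b$ with $(a,b)>0$. Then $b\notin\Phi_x$, since distinct simple roots of $\Phi_x$ never form an acute angle. Thus $s_b$ is $x$-minimal and lowers the height of $a$. By induction, a minimal element makes $a$ simple, so $B_{s_a}$ occurs. The same argument applies to the roots vanishing at $v$.

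Finally, the endomorphisms of a bimodule that factor through $\mathcal S$ form an $R$-submodule. Hom commutes with completion. So this submodule contains the identity if all its completions do. ∎

## 4. The skein category of the annulus

Let $H$ be the skein category of the annulus, which is pivotal under radial stacking. Rotating the annulus once gives a monoidal automorphism $\theta$ of its identity functor. We have
$$\mathrm{Sk}_G(M_{g,n})\cong S(\Sigma;H,\theta^{\pm n}).\tag{3}$$
Indeed, cutting $\Sigma^\circ\times S^1$ along $2g$ annuli expresses its skein module as (2). Filling in the fibre over $p$ imposes slides over its meridian. The meridian is the horizontal curve with $\pm n$ Dehn twists along the fibre, which gives the twisted slides.

Until §4.2, assume that $G$ is a product of a simply connected group and a torus. Put $Z=R^W$ and $\delta=\sum_w\operatorname{sgn}(w)e^{w\rho}$. We use the following known results.

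- $R$ is a free Frobenius $Z$-algebra with trace $f\mapsto\sum_w w(fe^\rho/\delta)$. Hence $R$ and the Demazure operators generate $\mathrm{End}_Z R$. The stabiliser of $x$ in $W$ is generated by the $s_\alpha$ with $e^\alpha(x)=1$. (Pittie, Steinberg, Demazure; see [St].)
- $\mathrm{Hom}_H(1,V)=(\mathcal O_q(G)\otimes V)^{\rm inv}$ [CK, §2]. Through the double braiding, $\mathcal O_q(G)$ acts on modules as the ad-finite part of the quantum group, with centre $Z$.
- $\mathrm{Hom}_H(1,V)$ is $Z$-free of rank $\dim V_0$ [JL1].
- The annihilator in $\mathcal O_q(G)$ of any Verma module is generated by its intersection with $Z$ [JL2].

### 4.1 A Whittaker functor

**Theorem 3.** *There is a monoidal functor $\kappa$ from $H^X$ to $Z$-bimodules such that:*

(a) *$\kappa$ is fully faithful in each degree $\beta$;*

(b) *$R\otimes_Z\kappa(V)\otimes_ZR\in\mathcal S$;*

(c) *every object of $\mathcal S$, restricted to $Z$, is a summand of a sum of bimodules $\kappa(V)$.*

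Order the simple roots and put $q_i=q^{d_{\alpha_i}}$. Define weights $\eta_i'$ of the derived group by
$$(\eta_i',\alpha_j)=0,\quad d_{\alpha_i},\quad(\alpha_i,\alpha_j)\qquad\text{for } j<i,\quad j=i,\quad j>i,$$
and put $\eta_i=\alpha_i-\eta_i'$. Twist the quantum group by the antisymmetric form $\varkappa$ with $\varkappa(\alpha_i,\cdot)=(\eta_i'-\alpha_i/2,\cdot)$, taken to be zero on central directions. This does not change the ribbon category.

Let $E_i^0,F_i^0,K_\lambda$ be the standard generators. The elements
$$e^\lambda=K_{2\lambda}\ (\lambda\in X),\qquad E_i=E_i^0K_{\alpha_i/2-\eta'_i},\qquad F_i=K_{\alpha_i/2-\eta'_i}F_i^0$$
generate a Hopf subalgebra $\mathbf U$. It has $[E_i,F_j]=\delta_{ij}(e^{\eta_i}-e^{-\eta_i'})/(q_i-q_i^{-1})$ and coproduct
$$E_i\mapsto E_i\otimes1+e^{\eta_i}\otimes E_i,\qquad F_i\mapsto F_i\otimes e^{-\eta_i'}+1\otimes F_i .$$
As in [Sev], the twisted Serre relations admit the character $F_i\mapsto1$. Put
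$$\mathrm{Wh}(N)=N\Big/\sum_i(F_i-1)N.$$
This functor preserves short exact sequences of $\mathbf U^-$-free modules.

The braiding is a Cartan factor times the canonical element of $\mathbf U^-\otimes\mathbf U^+$. In the double braiding with a vector of weight $\mu$, the Cartan factors combine to $e^\mu$. So the double braiding with $V$ lies in $\mathbf U\otimes\mathrm{End}V$. Threading $N$ through the hole of the annulus therefore gives an action $N\mapsto N\otimes V$ of $H$.

For $(V,\beta)\in H^X$, let $N*V$ be $N\otimes V$ with $F_i$ rescaled by $q^{2(\eta_i',\beta)}$ and $E_i$ by the inverse. This rescaling is conjugation by a group-like Cartan element $k_\beta$, which is multiplicative in $\beta$ and acts on finite-dimensional modules. Acting by $k_\beta^{\pm1}$ on $V'$ gives coherent isomorphisms $(N*V)*V'\cong N*(V\otimes V')$. Thus $H^X$ acts by $*$.

Let $\Delta_x$ be the Verma module with generator $m$ of weight $xq^{-2\rho}$. An element $z\in Z$ acts on it by $z(x)$. Let $\Delta^\mu$ be the Verma module over $R$ with fibres $\Delta_{t_\mu x}$. Then $\Delta^0*V$ has a Verma flag with layers $\Delta^\mu\otimes V_\mu$. Put
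$$\mathcal E(V)=\mathrm{Wh}(\Delta^0*V).$$
This is an $(R,Z)$-bimodule, identified with $R\otimes V$ by $v\mapsto[m\otimes v]$.

*Step 1: descent to $Z$.* The coproduct gives
$$[F_in\otimes v]=[n\otimes C_iv],\qquad C_i=(q^{-2(\eta_i',\beta)}-F_i)e^{\eta_i'}.$$
The operator $C_i$ is triangular. Its diagonal entries $q^{2(\eta_i',\mu-\beta)}$ lie in $q_i^{2\mathbb Z}$ and are distinct along $\alpha_i$-strings. So $C_i=\sum_kq_i^{2k}\pi_k$ for projectors $\pi_k$. Define
$$A_i=\sum_ke^{k\alpha_i}\pi_k,\qquad (s_i\sigma)(x)=A_i(x)\sigma(s_ix)\quad\text{for }\sigma\in\mathcal E(V).$$
Clearly $s_i^2=1$.

If $e^{\alpha_i}(x)=q_i^{2l}$ with $l>0$, the vector $F_i^lm$ defines a *simple embedding* $\iota:\Delta_{s_ix}\to\Delta_x$. It satisfies $\mathrm{Wh}(\iota)=1$ and $\mathrm{Wh}(\iota*V)=C_i^l=A_i(x)$. Homomorphisms between Verma modules are unique up to a scalar, and $\mathrm{Wh}=1$ fixes that scalar. So the braid relations hold at the Zariski dense set of points $q^{2\lambda}$ with $\lambda$ regular dominant, and hence everywhere. By the same density, this $W$-action commutes with the right action of $Z$.

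Since $A_i\equiv1\bmod(1-e^{\alpha_i})$, the Demazure operators preserve $\mathcal E(V)$. Hence
$$\mathcal E(V)=R\otimes_Z\kappa(V),\qquad \kappa(V):=\mathcal E(V)^W,$$
and $\kappa(V)$ is projective as a left module.

*Step 2: monoidality.* Fix $\sigma\in\kappa(V)$. Call $\iota:\Delta_y\to\Delta_x$ *compatible* if $\mathrm{Wh}(\iota*V)\sigma(y)=\mathrm{Wh}(\iota)\sigma(x)$. Simple embeddings are compatible. So is every $\iota$ for which $x=\zeta q^{2\lambda}$ with $\zeta$ central and $\lambda\in X$ regular. To see this, embed both modules in the dominant one by simple embeddings, on which $\mathrm{Wh}$ and $\mathrm{Wh}(-*V)$ are invertible.

Let $N$ be a weight module over $R$ with a finite flag of modules $\Delta^\mu$. Over $\mathbb K$ it is a sum of Verma modules. Applying $\sigma\circ t_\mu$ on each summand gives a natural map
$$\sigma_N:\mathrm{Wh}(N)_{\mathbb K}\to\mathrm{Wh}(N*V)_{\mathbb K}.$$
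We claim that $\sigma_N$ has no poles. Both lattices are free, so we may localise at a prime divisor $D$, with uniformiser $\varpi$.

Suppose that $\Delta^\mu$ and $\Delta^\nu$, with $\mu\neq\nu$, have the same central character on $D$. Then some $\gamma=t_{-\nu}s_\alpha t_\mu$ fixes $D$ pointwise. At most one nontrivial element of $\Gamma$ does so. Hence central characters split $N$ into pieces involving at most two weights $\mu,\nu$. The map $T\to T/W$ is generically étale along $t_\nu D$, since otherwise $\mu=\nu$. So $z\circ t_\mu-z\circ t_\nu$ is a uniformiser for some $z\in Z$.

A piece with two weights is an extension $0\to N'\to N\to N''\to0$, where $N'$ is a sum of copies of $\Delta^\mu$ and $N''$ is a sum of copies of $\Delta^\nu$. The generic projection to $N'$ is $(z-z\circ t_\nu)/(z\circ t_\mu-z\circ t_\nu)$, which takes values in $\varpi^{-1}N'$. Thus there is an exact sequence
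$$0\to N\to\varpi^{-1}N'\oplus N''\xrightarrow{(1,-\iota)}\varpi^{-1}N'/N'\to0,$$
where $\iota$ is a matrix of Verma homomorphisms over $\mathbb C(D)$.

If $\iota\ne0$, then $\mu-\nu=l\alpha$ for an integer $l\neq 0$, and $t_\mu D$ is a component of $\{e^\alpha=q^{2ld_\alpha}\}$. The points $\zeta q^{2\lambda}$ with $\lambda$ regular are dense there, because $\ker e^\alpha$ is connected modulo the centre. So $\iota$ is compatible. Both $\mathrm{Wh}$ and $\mathrm{Wh}(-*V)$ preserve the exact sequence, and the claim follows. We have also shown:

> (∗) The generic summands $\Delta^\mu$ and $\Delta^\nu$ split apart along $D$, unless $D\subset\{\xi_a=1\}$ for an affine root $a$ with $s_a(-\mu)=-\nu$.

We now have a natural map $\mathrm{Wh}(N)\otimes_Z\kappa(V)\to\mathrm{Wh}(N*V)$. It is an isomorphism on Verma modules, and hence on all $N$. Taking $N=\Delta^0*V'$ gives
$$\mathcal E(V')\otimes_Z\kappa(V)\cong\mathcal E(V'\otimes V).$$
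This is $W$-equivariant. Indeed, at $x=q^{2\lambda}$ with $\lambda$ far from the walls, the modules split into Verma modules, and for a simple embedding $\iota$ the map $\iota*V'$ is a matrix of compatible maps.

Taking invariants gives the monoidal structure on $\kappa$. It is associative and natural because, generically, it is composition of natural transformations.

*Step 3: proof of (a).* By rigidity it suffices to treat $\mathrm{Hom}_H(1,V)$ with $\beta=0$. Let $\mathfrak m\subset Z$ be a maximal ideal. Choose $x$ over it that is maximal in $Wx$ for the dominance order. By [JL2], an element $\varphi\notin\mathfrak m\,\mathrm{Hom}_H(1,V)$ gives a nonzero map $\Delta_x\to\Delta_x\otimes V$.

Its image lies in the part of the Verma flag with $\mu\ge0$. The layers with $\mu>0$ have other central characters, so the image in $\Delta_x\otimes V_0$ is nonzero. Thus $\mathrm{Wh}(\varphi)\neq0$ at $x$.

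The map $\mathrm{Hom}_H(1,V)\to\kappa(V)$ is therefore injective modulo every $\mathfrak m$, so it is split injective. Its image has rank $\dim V_0$ and lies in $\mathrm{Hom}(Z,\kappa(V))$, a submodule of the same rank. The two are equal.

*Step 4: proof of (b) and (c).* First, $R\otimes_ZR\in\mathcal S$ by Lemma 2. Indeed, each completion is a minimal graph times $O_x\otimes_{O_x^{W'}}O_x$, where $W'=\mathrm{Stab}_W(x)$ is a standard parabolic subgroup of $W_x$. The latter is the Soergel bimodule of the longest element of $W'$.

Let $\mathcal T$ consist of the summands of sums of completions of the $\kappa(V)$ at pairs of points of $T/W$. Define $\mathcal T'$ likewise from the restrictions of objects of $\mathcal S$. Both are closed under tensor products, and $\mathcal T$ is closed under duals. By the last paragraph of the proof of Lemma 2, it suffices to prove $\mathcal T=\mathcal T'$.

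Call $x$ *regular* if $\mathrm{Stab}_W(x)=1$. Every $\Gamma$-orbit contains regular points, and at such a point the completion of $Z$ is $O_x$. For $x$ regular and $\gamma$ $x$-minimal, let $J_\gamma$ be $O_x$ with $z$ acting on the right by $z\circ\gamma$.

We claim that $J_\gamma\in\mathcal T$. Put $v=\gamma^{-1}(0)$, and let $V$ be simple with extremal weight $-v$. By (∗), near $x$ the module $\Delta^0*V$ splits according to the $W_x$-orbits of $-\mu$. The point $0$ is in the open chamber of $W_x$, and $v$ is in the closed chamber. So $v$ is the unique point of $W_xv$ nearest to $0$. All weights of $V$ have length at most $|v|$. The summand for $W_xv$ is therefore $\Delta^{-v}$, and applying $\mathrm{Wh}$ gives $J_\gamma$. Its transpose $J_\gamma^t$ is a dual, so it also lies in $\mathcal T$.

Let $r=s_a$ be simple in $W_x$. Coroots are primitive, so some $v\in X$ has $a(v)=0$ and $b(v)>0$ for all other $b\in\Phi_x^+$. Choose an $x$-minimal $\gamma\in Wt_{-v}$. Then $\mathrm{Stab}_W(\gamma x)=\{1,\gamma r\gamma^{-1}\}$, so $J_\gamma\otimes J_\gamma^t=B_r$.

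Every object of $\mathcal T'$ is a summand of a sum of bimodules $J^t_\gamma\otimes B_{r_1}\cdots B_{r_l}\otimes J_{\gamma'}$. Hence $\mathcal T'\subset\mathcal T$.

For the converse, take $x$ regular and maximal in $Wx$. Fix $\chi\in T/W$, and let $\Pi=\{\mu\in X:t_\mu x\in\chi\}$. Over $O_x$, the module $\Delta^0$ is projective in deformed category $\mathcal O$, because with this central character every vector of its highest weight is singular. So $\Delta^0*V$ is also projective. Consider the maps over $O_x$
$$O_x\otimes_Z\mathrm{Hom}_H(V,V')\to\mathrm{Hom}(\Delta^0*V,\Delta^0*V')\to\mathrm{Hom}(\mathcal E(V),\mathcal E(V')).$$
The composite is bijective by (a), and the second map is injective by generic semisimplicity. So both are bijective.

The indecomposables of $\mathcal T$ at $(x,\chi)$ thus correspond to indecomposable projectives. Each is determined by its simple quotient, so there are at most $|\Pi|$ of them. On the other hand, the generic classes of objects of $\mathcal S$ span $\mathbb Z[\Gamma]$. The generic classes of $\mathcal T'$ at $(x,\chi)$ therefore span $\mathbb Z^\Pi$, and $\mathcal T'$ has at least $|\Pi|$ indecomposables there. So the two categories agree at $(x,\chi)$.

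At a nonregular point, the unit is a summand of some $J^t_\gamma\otimes J_\gamma$. This reduces the claim to the regular case. ∎

### 4.2 Passage to $\mathcal S$

Now let $G$ be arbitrary.

**Proposition 4.** $\mathrm{Sk}_G(M_{g,n})\cong S(\Sigma;\mathcal S,\theta^{\pm n})$.

*Proof.* Choose a finite central cover $\tilde G$ as in §4.1, with data $\tilde X,\tilde R,\tilde Z$. The construction of §4.1 is graded by $\tilde X/X$, with $\deg e^\lambda=\lambda$, $\deg E_i=\eta_i$, and $F_i$ and $V$ in degree $0$. A strand $V_\lambda$ winding once around the annulus has degree $\pm\lambda$. So $H$ consists of the representations of $G$ and the morphisms of degree $0$. Similarly, $\tilde R\otimes_R-$ identifies $\mathcal S$ with a category of graded bimodules and maps of degree $0$.

Let $\mathcal B$ be the 2-category of graded bimodules with colours $\tilde Z$ and $\tilde R$ generated by $\kappa(H^X)$, by $\mathcal S$, and by the two bimodules $\tilde R$ between the colours. It is $X/Q$-graded by generic support.

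We claim that the two endomorphism categories of $\mathcal B^X$ are $H^X$ and $\mathcal S^X$, up to sums and summands. For $\beta\in Q$, the bimodule $\kappa(1,\beta)$ is free of rank one with equal left and right actions. So Theorem 3 gives the claim up to grading shifts. Shifts of $\tilde R$ are trivialised by the units $e^\lambda$. Every shift of $\tilde Z$ is a summand of some $\kappa(V_\lambda\otimes V_\lambda^*)$: compose coevaluation with a winding of $V_\lambda$. This proves the claim.

Next we make $\mathcal B$ pivotal. Give the colours $\tilde Z$ and $\tilde R$ the volume forms $\delta\,dx$ and $e^\rho dx$. Generically, each bimodule is a sum of fields that are finite over both sides. Trace forms give these a pivotal structure. Twist it by the ratio of the volume forms, so that a bubble carrying $f$ has value $\mathrm{Tr}(f\,\mathrm{vol}_{\rm in}/\mathrm{vol}_{\rm out})$.

This structure preserves the lattices. For $\tilde R$ it gives the Frobenius trace. On $\mathcal S$ it is the structure of §3 changed by $\epsilon_\gamma=\gamma(e^\rho)/e^\rho$. All other bimodules are summands of products of these.

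It also agrees with the pivotal structure of $H$. By full faithfulness, the two could differ only by a scalar function $c_\mu$ on each generic isotypic part of $\kappa(V)$. In both structures, a $V$-bubble around $z\in\tilde Z$ has value
$$\delta^{-1}\sum_\mu\dim V_\mu\cdot(z\delta)\circ t_\mu .$$
For $H$, this follows by evaluating on $V_\lambda$ with $\lambda\gg0$ and using the quantum dimension formula. The characters $z\mapsto z\circ t_\mu$ are linearly independent, so $c_\mu=1$.

The two automorphisms called $\theta$ also agree, up to the direction of rotation. Rotation acts on $\Delta^\mu\subset\Delta^0\otimes V$ by the ratio of ribbon elements, which is $e^\mu q^{(\mu,\mu)}=(u\circ t_\mu)/u$. Since $u$ is $W$-invariant, $\theta$ extends to $\mathcal B$.

Lemma 1(a) applies to each colour. The bubble with $\tilde R$ inside has value $1$. Conversely, the values of disc diagrams with outer colour $\tilde R$ and some region of colour $\tilde Z$ span an ideal of $R$. This ideal contains $\delta e^{-\rho}$. It is stable under encircling by $B_s$ and $R\omega$, and hence under $\Gamma$. Every $X$-orbit in $T$ is Zariski dense, so it is the unit ideal.

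Finally, $\epsilon^{2-2g}$ is conjugation by a unit of $R$, because $2\rho\in X$. Now apply (3) and Lemma 1(b),(c). ∎

## 5. An equivariant module on $T$

Put $\mathcal M=S(\Sigma^\circ;\mathcal S)$, with $R$ acting next to the puncture. The *germ* of an element at $x$ is its image in $\mathcal M_x=O_x\otimes_R\mathcal M$. Equalities of elements and of submodules can be checked on germs.

**Lemma 5.** *We have $\mathcal M_x=S(\Sigma^\circ;\mathcal S_x)$. The same holds for $\mathcal S_v$ and $\mathcal S_{x,v}$.*

*Proof.* Complete (2) at $x$. Each Hom space splits according to the points of $T$ that colour the corners of the disc. Moving a function along the side of a band is one of the coend relations. It kills every summand in which the two corners joined by that side have different colours. The boundary is connected, so only the summand with all colours equal to $x$ survives.

Global morphisms are dense in completed morphisms. For fixed objects, the relations they impose span a submodule of a finitely generated $O_x$-module, and such a submodule is closed. So they imply all the completed relations. Lemma 2 finishes the proof. ∎

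Concretely, the germ of a diagram is the sum of its colourings that have colour $x$ at $p$. The same argument applies to diagrams with a marked strand next to $p$.

**Lemma 6.** *The group $\Gamma$ acts semilinearly on $\mathcal M$ so that a loop $B$ around $p$ acts as*
$$\mathrm{ch}B=\sum_\gamma\operatorname{sgn}(\gamma)\operatorname{rk}_\gamma(B)\,\gamma,$$
*where $\operatorname{rk}_\gamma$ is the generic multiplicity of $\mathbb K\gamma$. An $x$-minimal $\gamma$ acts on $\mathcal M_x$ by transport of structure $\gamma_*$.*

*Proof.* Loop operators are additive and multiplicative in $B$. On germs they depend only on the completions of $B$, hence only on $\mathrm{ch}B$. The elements $\mathrm{ch}B_s=1-s$ and $\mathrm{ch}R\omega=\pm\omega$ generate $\mathbb Z[\Gamma]$. This defines the action.

Push a loop labelled by a minimal graph onto the spine of $\Sigma^\circ$. It conjugates the diagram and multiplies it by $\operatorname{sgn}(\gamma)^{1-2g}$. So minimal elements act by $\gamma_*$.

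It remains to check semilinearity for a simple reflection $r\in W_x$. The endomorphism $b\mapsto fb-b\,r(f)$ of $B_r$ factors through the unit, with trace $f-r(f)$. The loop operator $\ell=1-r$ therefore satisfies $f\ell-\ell\,r(f)=f-r(f)$, as required. ∎

**Lemma 7.** *Let $D\in\mathcal M_x$ be a diagram in certain generators $B_r$ and $O_x\omega$. Suppose that $\gamma\in\Gamma$ sends the roots of these $r$ to simple roots of $\Phi_{\gamma x}$, and conjugates these $\omega$ into $\Omega_{\gamma x}$. Then $\gamma D=\gamma_*D$.*

*Proof.* By Lemma 6 we may assume that $\gamma=w\in W_x$.

A diagram labelled by bounded complexes has a value in $\mathcal M_x$: sum over the homological degrees of the edges, with Koszul signs. As a function of the coupons, this value is a chain map to a complex concentrated in degree zero, because each edge contributes its differential twice with opposite signs. So it defines a map $S(\Sigma^\circ;K^b\mathcal S_x)\to\mathcal M_x$. A loop acts as the alternating sum of its terms.

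The Rouquier complexes $P_r=[O_x\to B_r]$, with $B_r$ in degree $0$, are invertible and satisfy the braid relations [Rou]. Their product $P_w$ along a reduced expression is quasi-isomorphic to $O_xw$. Its loop acts as $\operatorname{sgn}(w)w$.

If $w$ sends the root of $r$ to that of $r'$, then $P_wP_r\cong P_{wr}\cong P_{r'}P_w$. The object $B_r$ is the cocone of a generator of $\mathrm{Hom}(P_r,O_x[1])\cong O_x/(\alpha_r)$. Hence $P_wB_rP_w^{-1}\cong B_{r'}$. Each $\omega$ in $D$ commutes with $w$, since $w\omega w^{-1}\omega^{-1}\in W_x\cap\Omega_x=1$. So its graph commutes with $P_w$.

Thus $P_wBP_w^{-1}$ is homotopy equivalent to a bimodule in degree $0$, for every label $B$ of $D$. Taking $H^0$ identifies this bimodule canonically with $w_*B$.

Now push the $P_w$-loop onto the spine and use these identifications. We obtain a diagram with labels $w_*B$. Its coupon is a map of torsion-free bimodules, so it can be computed generically, where $P_w$ is the graph of $w$. As in Lemma 6, the result is $\operatorname{sgn}(w)w_*D$. ∎

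Let $\mathcal K_x\subset\mathcal M_x$ be the $O_x\rtimes\Gamma_x$-submodule generated by the elements $(1+r)(D-D')$, where $D$ and $D'$ differ by an untwisted slide of a $B_r$-strand. For an integer $e$, define a twisted action by $\gamma\star m=\theta_\gamma^e\,\gamma(m)$.

**Lemma 8.** *The $\mathcal K_x$ are the germs of a $\Gamma$-stable submodule $\mathcal K$. For $\mathcal N=\mathcal M/\mathcal K$, we have $S(\Sigma;\mathcal S,\theta^e)=H_0(\Gamma,\mathcal N)$, taken with respect to $\star$.*

*Proof.* A $B_s$-loop carrying $\theta^e$ acts as $1-s\star$, since $\theta^e-\theta_s^e\,\mathrm{id}$ factors through the unit with trace $1-\theta_s^e$. Sliding loops off the puncture therefore imposes $\gamma\star m=m$. These relations include the slides of the invertible strands $R\omega$.

Let $\mathcal K$ be generated over $R\rtimes\Gamma$ by the elements $y=(1+s\star)(D-D')$ for twisted slides of $B_s$. Modulo the coinvariant relations, $y$ equals $2(D-D')$.

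The multiples $fy$ impose nothing further. If $s(f)=f$, then $f$ passes through the strand, so $fy$ has the same form as $y$. If $s(f)=-f$, then $fy=\frac12(1-s\star)fy$. This proves the formula.

It remains to compute the germs. Let $s=s_a$. If $a\notin\Phi_x$, then $B_s$ splits into two graphs near $x$ and $sx$. There $D-D'$ lies in the image of $1-s\star$, so $y$ has zero germ.

If $a\in\Phi_x$, then $\theta_s^e=s(f)/f$ for a local power $f\in O_x^\times$ of $\xi_a$. Multiplication by $f$ turns the twisted generators into the untwisted ones. By Lemma 5, they generate all the local relations for $s$. Every simple reflection of $W_x$ is carried to a simple affine reflection by a minimal element. So the germ is $\mathcal K_x$, independently of $e$. ∎

## 6. Proof of Theorem B

Reversing orientation changes $n$ to $-n$ and $q$ to its Galois conjugate $q^{-1}$. By Proposition 4 and Lemma 8, it therefore suffices to compute $H_0(\Gamma,\mathcal N)$ for $e=-|n|$.

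The *rank* of a finite subgroup of $\Gamma$ is the codimension of its fixed space in $X_{\mathbb R}$. A *flat* is a component $L\subset T$ of the fixed locus of such a subgroup. It is a coset of a subtorus, with a rational tangent space $\mathfrak a$. Its stabiliser in $X$ is $X_{\mathfrak a}=X\cap\mathfrak a$. Flats modulo $X$ are exactly the strata $Y$, and $\mathrm{Stab}_\Gamma(L)/X_{\mathfrak a}=N_Y$.

**The filtration.** Let $\mathcal N_k\subset\mathcal N$ be spanned by the $\Gamma$-translates of the $\mathcal S_v$-diagrams, for $v$ in the closed alcove with $\operatorname{rank}\Gamma_v\le k$. We claim:

> (∗∗) The germ $(\mathcal N_k)_x$ is spanned by the $\Gamma_x$-translates of the $\mathcal S_{x,v}$-diagrams, for $v$ in the closed chamber with $\operatorname{rank}(\Gamma_x\cap\Gamma_v)\le k$.

One inclusion follows from Lemmas 5 and 6. For the other, perturb $v$ to a generic point of the fixed space of $\Gamma_x\cap\Gamma_v$. This keeps $v$ in the closed chamber, leaves $\Gamma_x\cap\Gamma_v$ unchanged, and makes its rank equal to that of $\Gamma_v$. Choose an alcove inside the chamber with $v$ in its closure. An element carrying it to the fundamental alcove is $x$-minimal. Lemmas 5 and 6 now give the claim.

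Taking $v=\bar x$ shows that $\mathcal N/\mathcal N_{k-1}$ is supported on flats of codimension at least $k$. In particular, $\mathcal N_{\dim T}=\mathcal N$.

**Invariant generators.** Let $\mathfrak a$ be the direction of the fixed space of $\Gamma_v$. Put $R^{\mathfrak a}=\mathbb C[X\cap\mathfrak a^\perp]$ and write
$$R=R^{\mathfrak a}\otimes\mathbb C[z_1^{\pm1},\dots,z_d^{\pm1}]$$
with monomials $z_i$. Since $q$ is not a root of unity, $X_{\mathfrak a}$ acts on distinct monomials in $z$ by distinct characters.

The generators of $\mathcal S_v$ are graded by $z$-degree. So the $\mathcal S_v$-diagrams are generated over $R$ by those with coupons of degree zero. Let $D$ be such a diagram and $\lambda\in X_{\mathfrak a}$. The translation $t_\lambda$ commutes with $\Gamma_v$ and fixes the affine roots vanishing at $v$. Applying Lemma 7 to every germ gives
$$t_\lambda D=(t_\lambda)_*D=D.$$

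**The collapse.** Put $\mathcal G_k=\mathcal N_k/\mathcal N_{k-1}$. For a flat $L$ of codimension $k$ and direction $\mathfrak a$, let $E_L\subset\mathcal G_k$ consist of the $X_{\mathfrak a}$-invariant elements supported on $L$.

The support of any $X_{\mathfrak a}$-invariant element is closed and stable under the subtorus of $\mathfrak a$. It lies in countably many flats of codimension at least $k$. It is therefore a finite union of flats of direction $\mathfrak a$, and multiplication by elements of $R^{\mathfrak a}$ separates these flats. So the $E_L$ generate $\mathcal G_k$. Distinctness of the characters, and then of the supports, gives
$$\mathcal G_k=\bigoplus_LR\otimes_{R^{\mathfrak a}}E_L .\tag{4}$$
Moreover, $E_L$ is spanned over $R^{\mathfrak a}$ by the $L$-components of translates of degree-zero diagrams.

We claim that $H_0(X,\mathcal N)$ has a $W$-stable filtration with quotients $H_0(X,\mathcal G_k)$.

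If $e\ne0$, then under $\star$ the group $X_{\mathfrak a}$ permutes the $z$-degrees in (4) freely. The higher $X$-homology of every $\mathcal G_k$ vanishes, and the claim follows.

If $e=0$, then $H_0(X,\mathcal G_k)=\bigoplus_{L\bmod X}E_L$. At the generic point of $L$, the module $\mathcal N/\mathcal N_{k-1}$ equals $\mathcal G_k$, so its localisation there is $\mathbb C(z)\otimes E_L$. Expand in $\mathbb C((z_1))\cdots((z_d))$ and take the constant term. This gives an $X_{\mathfrak a}$-invariant map to $E_L$ that is the identity on $E_L$.

Do this for one $L$ in each $X$-orbit, and translate. Each element is nonzero at only finitely many of these generic points. So we obtain a left inverse to $H_0(X,\mathcal G_k)\to H_0(X,\mathcal N/\mathcal N_{k-1})$. This proves the claim.

Taking $W$-coinvariants is exact. Hence
$$H_0(\Gamma,\mathcal N)\cong\bigoplus_{L\bmod\Gamma}H_0\big(\mathrm{Stab}(L),\,R\otimes_{R^{\mathfrak a}}E_L\big).\tag{5}$$

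**Identification of $E_L$.** Let $Y$ be the image of $L$. Loops define an action of $\Gamma_Y$ on $S(\Sigma^\circ;\mathcal S_Y)$ as in Lemma 6. Let $C_Y$ be the quotient by the $\mathbb C[\mathfrak n]\rtimes\Gamma_Y$-submodule generated by the elements $(1+r)(D-D')$ and the degenerate diagrams. The argument of Lemma 8 gives
$$H_0(W_Y,C_Y)=\mathrm{Cusp}_g(Y).$$

Choose $y\in L$ outside all smaller flats. Functions on $\mathfrak a$ pass through all strands of $\mathcal S_y$. So Lemmas 5 and 8, together with (∗∗) and (4), give
$$\mathbb C[[\mathfrak a]]\otimes E_L=(\mathcal G_k)_y=O_y\otimes_{\mathbb C[\mathfrak n]}C_Y .$$
The module $C_Y$ is graded. It is finitely generated by (2), since $\mathcal S_Y$ has finitely many graded indecomposables up to shift. The display shows that it is supported at $0$. Thus $C_Y$ is finite-dimensional, and the right side is $\mathbb C[[\mathfrak a]]\otimes C_Y$.

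Consider a translate of a degree-zero diagram that contributes to $E_L$. Its germ lies in $1\otimes C_Y$ and is independent of $y$. Indeed, the coupon is constant along $\mathfrak a$. The splittings in Lemma 2 are the same for all such $y$. The group $\Gamma$ acts by transport and by $B_r$-loops, and both are defined over $\mathbb C[\mathfrak n]$.

Taking germs therefore maps $E_L$ to $C_Y$. By the display, this map is an isomorphism. Since it is independent of $y$, it is $\mathrm{Stab}(L)$-equivariant, with $N_Y^+$ acting by transport.

**The theta functions.** The formal neighbourhood of $L$ is equivariantly the product of $L$ and the formal neighbourhood of $0$ in $\mathfrak n$. Hence
$$R\otimes_{R^{\mathfrak a}}E_L=\mathcal O(L)\otimes C_Y.$$
For $\gamma\in\mathrm{Stab}(L)$, the monomial $\theta_\gamma$ is $\theta_\gamma|_L$ times the exponential of a linear form on $\mathfrak n$. These linear forms vanish for $\gamma\in X_{\mathfrak a}$. They form a cocycle of the finite group $N_Y$, which is a coboundary. So we may replace $\theta$ by $\theta|_L$. The group $W_Y$ then acts trivially on $\mathcal O(L)$.

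Pair Laurent series with Laurent polynomials by the constant term. The dual of $H_0(X_{\mathfrak a},\mathcal O(L))$ becomes the space of formal Laurent series $f$ on $L$ satisfying
$$\theta_{t_\lambda}^{|n|}\,t_\lambda(f)=f\qquad(\lambda\in X_{\mathfrak a}).$$
For $n=0$ these are the constants. For $n\neq0$ their coefficients have Gaussian decay, since $|q|<1$, so they converge. In both cases the space is $H^0(Y,\Theta^{|n|})$, equivariantly for $N_Y$. Substituting in (5) proves Theorem B. ∎

## 7. Duality and examples

*Proof of Theorem A.* The dimension in Theorem B does not depend on $\tau$ or on the invariant form. Indeed, the formula makes sense on the connected family of all $\tau$ and all real invariant positive forms. The strata and their groups are constant in this family. The theta functions form vector bundles with finite group actions, so their multiplicities are constant too.

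We may therefore describe $G^\vee$ using the same form, the character lattice $X^\vee$, the roots $\alpha^\vee$, and $\tau'=-1/\tau$. Choose $\tau$ so that both quantum parameters are transcendental.

The map $x\mapsto x'=x/\tau$ carries $X^\vee+\tau X$ to $X+\tau'X^\vee$. So it identifies the two abelian varieties $W$-equivariantly. Since $d_{\alpha^\vee}=1/d_\alpha$, condition (1) becomes
$$(\alpha^\vee,x')\in\mathbb Z+\tau'd_{\alpha^\vee}\mathbb Z .$$
The strata, the groups $W_Y\subset\Gamma_Y\subset N_Y$, and their actions on $\mathfrak n$ therefore agree. Hence so do the representations $\mathrm{Cusp}_g(Y)$.

Finally, $u'(x')=u(x)^{-1}$. So $f\mapsto fu^m$ identifies the equivariant bundles $\Theta^m$. The two sums in Theorem B agree term by term. ∎

Let $c_k(g)$ be the dimension of $\mathrm{Cusp}_g$ when $W_Y=\Gamma_Y=S_k$ acts on its reflection representation.

**Corollary 9.** *We have*
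$$1+\sum_{N\ge1}\dim\mathrm{Sk}_{GL_N}(M_{g,n})\,t^N=\prod_{k\ge1}(1-t^k)^{-c_k(g)\max(1,|n|k)} .$$

*Proof.* Here $A=E^N$ for an elliptic curve $E$. The strata are the partial diagonals, and $W_Y=\Gamma_Y$. By (2), $\mathrm{Cusp}_g$ is a tensor product over the blocks, and so is the space of theta functions. On a block of size $k$, the bundle $\Theta$ has degree $k$. The group $N_Y^+$ permutes blocks of equal size, so its invariants are symmetric powers. ∎

This proves the positivity conjecture of [BJVV] for all $M_{g,n}$. For $g=1$, the value on $T^3$ from [GJV] forces $c_k(1)=1$. We then recover the exponents $|n|k$ of [BJVV].

For the remaining examples, suppose that $Y$ is a point with $W_Y=1$ and that $\Gamma_Y$ has prime order $l$. In (2), each nontrivial labelling of the bands contributes one dimension, and the trivial labelling is degenerate. So $\mathrm{Cusp}_g(Y)$ is a trivial representation of dimension $l^{2g}-1$.

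**Corollary 10.**
$$\dim\mathrm{Sk}_{SL_2}(M_{g,n})=\begin{cases}2^{2g+1}+2g-1+|n|/2,&n\text{ even},\\ 2^{2g}+2g+(|n|-1)/2,&n\text{ odd}.\end{cases}$$

*Proof.* The stratum $A$ contributes $\lfloor|n|/2\rfloor+1$. The other strata are the four 2-torsion points. Two of them satisfy (1) and contribute $c_2(g)$ each. At the other two, $W_Y=1$, and $W$ acts on the fibre of $\Theta$ by $+1$ and $-1$ respectively. Together these two contribute $2(4^g-1)$ for even $n$ and $4^g-1$ for odd $n$. The known value for $n=0$ [GM, DW] gives $c_2(g)=g$. ∎

For $g=1$ and $k\geq 0$ this gives $9+k$ when $n=2k$, and $6+k$ when $n=2k+1$. Both agree with Kinnear's independent computation [Kin].

For $SL_3$, the strata modulo $W$ are $A$, one curve, three points with $W_Y=S_3$, and three points with stabiliser $\mathbb Z/3$. Hence
$$\dim\mathrm{Sk}_{SL_3}(\Sigma_g\times S^1)=3^{2g+1}+g-2+3c_3(g).$$
At $g=1$ this is $29$, as in [GJV]. At $g=2$ it is divisible by $3$, which rules out the value $259$ given by the formula predicted in [Pei].

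## References

- [Bai] C.-Y. Bai, *Derived skein module*, arXiv:2606.11122.
- [BF] R. Bezrukavnikov, M. Finkelberg, *Equivariant Satake category and Kostant–Whittaker reduction*, arXiv:0707.3799.
- [BJVV] J. Bierent, D. Jordan, M. Vancraeynest, M. Vazirani, *The skein partition function of the mapping torus*, arXiv:2511.19139.
- [CDR] J. Campbell, G. Dhillon, S. Raskin, *Fundamental local equivalences in quantum geometric Langlands*, arXiv:1907.03204.
- [CK] S. Cautis, J. Kamnitzer, *Quantum K-theoretic geometric Satake: $SL_n$ case*, arXiv:1509.00112.
- [DW] R. Detcherry, M. Wolff, *A basis for the Kauffman skein module of the product of a surface and a circle*, arXiv:2001.05421.
- [Eb] J. N. Eberhardt, *K-theory Soergel bimodules*, arXiv:2208.01665.
- [GJV] S. Gunningham, D. Jordan, M. Vazirani, *Skeins on tori*, arXiv:2409.05613.
- [GM] P. Gilmer, G. Masbaum, *On the skein module of the product of a surface and a circle*, arXiv:1804.05746.
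- [JL1] A. Joseph, G. Letzter, *Separation of variables for quantized enveloping algebras*, Amer. J. Math. 116 (1994), 127–177.
- [JL2] A. Joseph, G. Letzter, *Verma module annihilators for quantized enveloping algebras*, Ann. Sci. École Norm. Sup. 28 (1995), 493–526.
- [Jor] D. Jordan, *Langlands duality for skein modules of 3-manifolds*, arXiv:2302.14734.
- [Kin] P. Kinnear, *Skein module dimensions of mapping tori of the 2-torus*, arXiv:2304.07332.
- [LY] G. Lusztig, Z. Yun, *Endoscopy for Hecke categories, character sheaves and representations*, Forum Math. Pi 8 (2020).
- [Pei] D. Pei, *Gauge theory and skein modules*, arXiv:2601.16213.
- [Rou] R. Rouquier, *Categorification of $\mathfrak{sl}_2$ and braid groups*, Contemp. Math. 406 (2006).
- [Sev] A. Sevostyanov, *Quantum deformation of Whittaker modules and the Toda lattice*, Duke Math. J. 105 (2000).
- [Soe] W. Soergel, *Kazhdan–Lusztig-Polynome und unzerlegbare Bimoduln über Polynomringen*, J. Inst. Math. Jussieu 6 (2007).
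- [St] R. Steinberg, *On a theorem of Pittie*, Topology 14 (1975).
- [Wal] K. Walker, *TQFTs*, notes, 2006. For the gluing formula see also S. Gunningham, D. Jordan, P. Safronov, arXiv:1908.05233, Theorem 2.5.
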